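\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{Absolutely singular diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\def\proof{\medskip\noindent{\bf Proof: }}
\def\remark{\bigskip\noindent{\bf Remark: }}
\def\eproof{\hfill$\Box$\bigskip}
\def\W{{\cal W}}
\def\G{{\cal G}}
\def\loc{{\rm loc}}

\begin{document}
\maketitle

\section*{Introduction}

Write $A_2$ for the automorphism $(x,y)\mapsto(2x+y,x+y)$ of ${\bf T}^2$, and
put $A_3=A_2\times{\rm id}$ on ${\bf T}^3$. A diffeomorphism $C^1$-close to
$A_3$ has invariant stable, unstable and center foliations, and its center
leaves are circles. Starting from examples of M.~Shub and A.~Wilkinson
\cite{SW}, D.~Ruelle and A.~Wilkinson \cite{RW} showed that the center
foliation can be absolutely singular.

\bigskip

\noindent{\bf Theorem: }{\em The map $A_3$ is accumulated by open sets of
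volume-preserving $C^2$ diffeomorphisms, each of which has a set of full volume
containing the same finite number of points of every center leaf.}

\bigskip

An invariant measure can therefore be smooth along the stable and unstable
leaves, atomic along the center leaves, and still be volume. This blocks the
classical approach to a more basic question: when does a diffeomorphism preserve
a volume at all, and how singular is its dynamics if it does not? For transitive
Anosov diffeomorphisms the answer is due to Liv\v{s}ic and Sinai \cite{LS} and
to Gurevich and Oseledets \cite{GO}. Either there is an invariant volume, or the
iterates of one wandering measurable set fill almost all of the manifold. In
that setting volume can be reconstructed from its conditional measures along the
invariant foliations, and this is what the theorem above rules out once there is
a center. We show that the alternative holds nevertheless.

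Let $M$ be a closed connected manifold of dimension $N$, with normalized
Riemannian volume $m$. Denote by $Jf$ the Jacobian of a diffeomorphism $f$ with
respect to $m$. We call $f$ {\em partially hyperbolic} if there are a continuous
invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s,E^u\neq0$, and
continuous positive functions $\sigma<\gamma<\Gamma<\tau$, with $\sigma<1<\tau$,
such that in some Riemannian metric
$$\|Df\,v^s\|<\sigma,\qquad \gamma<\|Df\,v^c\|<\Gamma,\qquad \tau<\|Df\,v^u\|$$
for all unit vectors $v^s\in E^s$, $v^c\in E^c$, $v^u\in E^u$. The bundles $E^s$
and $E^u$ are tangent to foliations $\W^s$ and $\W^u$. The map is
{\em accessible} if any two points are joined by a finite chain of arcs, each
lying in a leaf of $\W^s$ or of $\W^u$. If $f$ is of class $C^{1+\alpha}$, where
$0<\alpha\le1$, it is {\em center bunched} if the functions can be chosen so
that
\begin{equation}\label{e=bunch}
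\max\{\sigma,\tau^{-1}\}^\alpha<\gamma/\Gamma .
\end{equation}
For $\alpha=1$ this is the condition of Burns and Wilkinson \cite{BW}. It holds
for every $\alpha$ when $\dim E^c\le1$. Our main result is the following.

\bigskip

\noindent{\bf Theorem I: }{\em Let $f$ be a $C^{1+\alpha}$ diffeomorphism of $M$
that is partially hyperbolic, center bunched and accessible. Then exactly one of
the following holds.
\begin{itemize}
\item[(A)] $f$ preserves an ergodic probability measure $\rho\,m$, where $\rho$
is continuous and positive.
\item[(B)] $f$ is {\em absolutely singular}, in the following sense.
\begin{enumerate}
\item There is a Borel set $W$ whose iterates $f^nW$, $n\in{\bf Z}$, are
pairwise disjoint and cover all of $M$ except for a set $S$ of Hausdorff
dimension less than $N$. In particular, $S$ has full measure for every invariant
probability measure.
\item There are $C,c>0$ such that $\int\sqrt{Jf^n}\,dm\le Ce^{-c|n|}$ for all
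$n\in{\bf Z}$. For $m$-almost every $x$,
$$\limsup_{|n|\to\infty}\frac1{|n|}\log Jf^n(x)\le-2c.$$
\end{enumerate}
\end{itemize}
In case (B), every $C^1$ diffeomorphism sufficiently $C^1$-close to $f$ is
absolutely singular as well.}

\bigskip

Nothing is assumed about the center Lyapunov exponents, and $E^c$ need not be
integrable. When $\dim E^c=1$, accessibility is $C^1$-open and $C^r$-dense
\cite{Di,BHHTU}. So the theorem applies to an open and dense set of all the
$C^2$ diffeomorphisms near $A_3$. It also applies to every $C^2$ diffeomorphism
near the time-one map of a geodesic flow in negative curvature (see \cite{KK}).

The closest earlier results are due to P.~Zhang. For accessible, center bunched
$C^2$ maps, he showed that an absolutely continuous invariant probability
measure, if there is one, is a volume \cite{Z1}. He also obtained a partial
version of the Gurevich--Oseledets alternative: $m$ is either completely
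dissipative or ergodic as a quasi-invariant measure \cite{Z2}. These results do
not produce an invariant measure. They leave room for recurrent maps with an
infinite absolutely continuous invariant measure or with none, and for
dissipation at a subexponential rate. Theorem~I excludes all of these.

\remark The ergodicity theorem of \cite{BW} and the alternative of \cite{Z2}
require only {\em essential} accessibility, meaning that every measurable union
of accessibility classes has volume $0$ or $1$. That is not enough for
Theorem~I. Identify the third factor of ${\bf T}^3$ with
${\bf R}\cup\{\infty\}$ by $t=\tan\pi z$, and for small $b>0$ let
$$g(x,y,t)=(2x+y,\;x+y,\;t+b\sin2\pi x).$$
This is an analytic diffeomorphism close to $A_3$. If $\psi_n$ is the $n$th
Birkhoff sum of $b\sin2\pi x$ over $A_2$, then
$$Jg^n=\frac{1+t^2}{1+(t+\psi_n)^2}\ \ge\ \frac1{2(1+b^2n^2)},$$
so (B) fails. The terms of $\psi_n$ are orthogonal in $L^2$, so the $\psi_n$ are
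not uniformly bounded. Hence the Jacobians $Jg^n$ are not bounded away from
zero, and (A) fails too.

On the other hand, the complement of the torus $t=\infty$ is a single
accessibility class. Indeed, a loop of stable and unstable arcs in ${\bf T}^2$
acts on the $t$-line by a translation. The contractible loops give a connected
subgroup of ${\bf R}$. If it were trivial, the translations would define an
$A_2$-invariant homomorphism ${\bf Z}^2\to{\bf R}$, which must vanish. Then
$\sin2\pi x$ would be a continuous coboundary \cite{KK}, and the $\psi_n$ would
be bounded.

The H\"older condition on $Df$ cannot be dropped either. Kosloff \cite{Ko} has
constructed $C^1$ Anosov diffeomorphisms of ${\bf T}^2$ with no wandering set of
positive area and no absolutely continuous invariant measure.

\bigskip

Theorem I can be read as a statement of nonequilibrium statistical mechanics.
Call an invariant probability measure $\mu$ a {\em steady state} if it is an
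accumulation point of $\frac1n\sum_{j<n}f^j_*m$, or if it is physical (the
points whose forward orbits equidistribute to $\mu$ have positive volume). Its
{\em entropy production} is
$$e(\mu)=-\int\log Jf\,d\mu .$$
Ruelle \cite{Ru} showed that entropy production is nonnegative, and obtained
strict positivity for singular SRB measures with no zero Lyapunov exponent. In
case (B), every steady state satisfies $e(\mu)\ge2c$, whatever its exponents.
For physical measures this is the second assertion of (B2). For the others it
follows from the first, since Jensen's inequality gives
$\frac12\int\log Jf^n\,dm\le\log C-cn$.

Each of the five conditions below is thus incompatible with case (B). Each holds
in case (A), where $\log Jf$ is a continuous coboundary.

\bigskip

\noindent{\bf Corollary: }{\em Let $f$ be as in Theorem I. Each of the following
is equivalent to the existence of an invariant volume with continuous positive
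density.
\begin{enumerate}
\item Some steady state has zero entropy production.
\item $\int\log Jf\,d\mu=0$ for every invariant probability measure $\mu$.
\item $m$ is not completely dissipative: there is no measurable set whose
iterates are disjoint and cover $m$-almost all of $M$.
\item There are invariant probability measures of Hausdorff dimension
arbitrarily close to $N$.
\item $f$ is a $C^1$-limit of diffeomorphisms, each of which has some absolutely
continuous invariant probability measure.
\end{enumerate}}

\medskip

Condition 2 is the Liv\v{s}ic--Sinai criterion, with invariant measures in place
of periodic orbits. The replacement is needed, since $f$ may have no periodic
points.

\section{Proof of Theorem I}

We deduce Theorem I from a statement about measures that are not assumed to be
invariant.

Let $\W$ be one of the foliations $\W^s$, $\W^u$. We say that a Borel
probability measure $\mu$ is {\em uniformly smooth along} $\W$ if there is a
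constant $K$ with the following property. Every point of $M$ is interior to a
foliation box $Q$ in which $\mu$ disintegrates over the plaques $P$ as
$$\mu|_Q=\int\mu_P\,d\hat\mu(P),\qquad K^{-1}m_P\le\mu_P\le K\,m_P .$$
Here $m_P$ is the Riemannian volume of $P$, and the transverse measure $\hat\mu$
is arbitrary. The property passes to smaller boxes.

\bigskip

\noindent{\bf Theorem II: }{\em Let $f$ be as in Theorem I, and let $\mu$ be a
Borel probability measure that is uniformly smooth along both $\W^s$ and $\W^u$.
Then $C^{-1}m\le\mu\le Cm$ for some constant $C$.}

\bigskip

A {\em Gibbs $u$-state} is an invariant probability measure whose conditional
measures along $\W^u$ are absolutely continuous. A {\em Gibbs $s$-state} is a
Gibbs $u$-state for $f^{-1}$. For a $C^1$ partially hyperbolic diffeomorphism
$g$, let $\G(g)$ be the set of invariant probability measures $\mu$ whose
entropy along the unstable foliation is at least
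$\int\log|\det Dg|_{E^u}|\,d\mu$. We use this set only through three known
facts.

\begin{itemize}
\item[(F1)] If $g$ is $C^{1+\alpha}$, then $\G(g)$ is the set of Gibbs
$u$-states (a theorem going back to Ledrappier; see \cite[Proposition 5.2]{Y}).
This set is nonempty and convex, and its elements are uniformly smooth along
$\W^u$ (\cite{PS}; \cite[Section 11.2]{BDV}).
\item[(F2)] $\G(g)$ is weak$^*$ compact and depends upper semicontinuously on
$g$ in the $C^1$ topology \cite{Y}.
\item[(F3)] If $g$ is $C^1$, $\varphi$ is continuous, and
$\int\varphi\,d\mu<0$ for all $\mu\in\G(g)$, then the volume of
$\{\sum_{j=0}^{n-1}\varphi\circ g^j\ge0\}$ decays exponentially in $n$. This is
the large deviation theorem of Crovisier, Yang and Zhang \cite{CYZ}; see also
\cite{Do}.
\end{itemize}

\noindent For invariant measures, Theorem II has the following consequence.

\bigskip

\noindent{\bf Corollary: }{\em Let $f$ be as in Theorem I. A measure $\mu$ that
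is both a Gibbs $u$-state and a Gibbs $s$-state is ergodic and has a continuous
positive density with respect to $m$.}

\proof By (F1) and Theorem II, $\mu=e^hm$ for a bounded Borel function $h$. The
normalized restriction of $\mu$ to an invariant set of positive measure is again
a Gibbs $u$-state and $s$-state, so it too is equivalent to $m$. Hence $\mu$ is
ergodic.

Invariance means that $h-h\circ f=\psi$ almost everywhere, where $\psi=\log Jf$.
Since $\psi$ is H\"older, the series
$$H(x,y)=\sum_{j\ge0}\bigl(\psi(f^jy)-\psi(f^jx)\bigr)$$
defines a continuous function of pairs of points in a common stable plaque. Take
a compact set of $\mu$-measure greater than $1/2$ on which $h$ is continuous.
Let $X$ be the set of points whose forward orbits visit this set with frequency
greater than $1/2$ and satisfy $h-h\circ f=\psi$ at every step. Then $\mu(X)=1$.
Any two orbits in $X$ visit the compact set simultaneously infinitely often.
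Therefore $h(y)-h(x)=H(x,y)$ whenever $x,y\in X$ lie in a common stable plaque.

Let $h^+(x)$ and $h^-(x)$ be the limits, as $r\to0$, of the essential supremum
and the essential infimum of $h$ on $B(x,r)$. We claim that
\begin{equation}\label{e=cov}
h^\pm(x')-h^\pm(x)=H(x,x')
\end{equation}
for {\em all} $x,x'$ in a common plaque in the interior of a stable box. Given
$\epsilon>0$, choose open neighborhoods $O$ of $x$ and $O'$ of $x'$ such that
$h\le h^+(x')+\epsilon$ almost everywhere in $O'$, every plaque through $O$
meets $O'$, and $|H(y,y')-H(x,x')|<\epsilon$ for $y\in O$, $y'\in O'$ in a
common plaque. The points $y\in O\cap X$ with $h(y)\ge h^+(x)-\epsilon$ form a
set of positive measure. The conditional measures of $\mu$ are equivalent to
leaf volume, so the plaque of almost every such $y$ contains a point
$y'\in O'\cap X$ with $h(y')\le h^+(x')+\epsilon$. Hence
$h^+(x')-h^+(x)\ge H(x,x')-3\epsilon$. Exchanging $x$ and $x'$ gives
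(\ref{e=cov}) for $h^+$, and $h^-$ is treated in the same way.

Thus $h^+-h^-$ is constant on every stable leaf. Applying the argument to
$f^{-1}$ shows that it is constant on every unstable leaf, and so by
accessibility it is constant. As $h^+$ is upper and $h^-$ is lower
semicontinuous, both are continuous. Finally $h^+-h^+\circ f=\psi$ everywhere,
so $h-h^+$ is almost everywhere constant by ergodicity.\eproof

We now derive Theorem I. In case (A) the Jacobians $Jf^n$ are bounded away from
zero, so (A) and (B) exclude each other. If $\G(f)$ meets $\G(f^{-1})$, then (A)
holds by the corollary.

Suppose that these two compact convex sets are disjoint. By the Hahn--Banach
theorem, some continuous function $\varphi$ has negative integral for every
measure in $\G(f)$ and positive integral for every measure in $\G(f^{-1})$. By
(F2), the same is true of $\G(g)$ and $\G(g^{-1})$ for all $g$ in a
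$C^1$-neighborhood of $f$. We show that every such $g$ is absolutely singular.

For $n\ge1$ let $E_n=\{\sum_{j=0}^{n-1}\varphi\circ g^j<0\}$, so that
$g^nE_n=\{\sum_{j=1}^{n}\varphi\circ g^{-j}<0\}$. Apply (F3) to $g$ with the
function $\varphi$, and to $g^{-1}$ with the function $-\varphi\circ g^{-1}$. We
find that both $m(M\setminus E_n)$ and $m(g^nE_n)$ decay exponentially. The
Cauchy--Schwarz inequality, applied on $E_n$ and on its complement, gives
$$\int\sqrt{Jg^n}\,dm\le m(g^nE_n)^{1/2}+m(M\setminus E_n)^{1/2}\le Ce^{-cn}.$$
By a change of variables, the integral is unchanged when $n$ is replaced by
$-n$. So for $c'<c$ the function $\sum_{n\in{\bf Z}}e^{c'|n|}\sqrt{Jg^n}$ is
integrable, hence finite almost everywhere. This proves (B2).

Let $S$ be the invariant set on which
$\limsup_{|n|\to\infty}\frac1{|n|}\log Jg^n\ge0$. Following \cite{Z2}, put
$$W=\{x\notin S: Jg^n(x)\le1\hbox{ for all }n<0,\ \ Jg^n(x)<1\hbox{ for all }n>0\}.$$
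If $x\notin S$, then $Jg^n(x)\to0$ as $|n|\to\infty$. Moreover, $g^kx\in W$
exactly when $k$ is the last time at which this sequence attains its maximum. So
the sets $g^nW$ partition $M\setminus S$.

It remains to estimate the dimension of $S$. Each point of $S$ lies in
infinitely many of the sets $S_n=\{Jg^n\ge e^{-c|n|/2}\}$. Let $\Lambda\ge e^c$
be a Lipschitz constant for $g^{\pm1}$. Choose $\epsilon>0$ so that
$\log Jg^{\pm1}$ vary by at most $c/2$ on every $\epsilon$-ball. On the
$\epsilon\Lambda^{-|n|}$-neighborhood of $S_n$ we have $Jg^n\ge e^{-c|n|}$, so
by (B2) this neighborhood has volume at most $Ce^{-c|n|/2}$. Taking a maximal
disjoint family of balls of radius $\epsilon\Lambda^{-|n|}$ centered in $S_n$,
we see that $S_n$ is covered by $C'\Lambda^{N|n|}e^{-c|n|/2}$ balls of twice
that radius. Summing over $n$ gives
$$\dim_HS\le N-\frac{c}{2\log\Lambda}.$$
This proves (B1), and reduces Theorem I to Theorem II.

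\remark We do not know whether center bunching can be dropped. If $f$ preserves
$m$, the last corollary is the accessible case of the ergodicity theorem of
\cite{BW}. So Theorem~II without center bunching would imply the Pugh--Shub
ergodicity conjecture for accessible maps. The hypothesis is used twice below,
in (\ref{e=small}) and in (\ref{e=error}).

\bigskip

\noindent{\bf Proof of Theorem II:}
We compare the $\mu$-measures of small balls whose centers lie on a common
stable or unstable leaf. The mass of a ball is slid along $\W^u$ into a thin
set, carried along $\W^s$, and spread out again along $\W^u$. The thin sets are
relatives of the juliennes of \cite{GPS,BW}, and passing from balls to juliennes
and back is the scheme of \cite{BW}. There the scheme is applied to Lebesgue
density points of a set. Here it yields an inequality at every point, for a
measure that may a priori be singular. No center foliation, true or fake, is
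used.

Put $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$. Declare $E^s$, $E^c$,
$E^u$ to be orthogonal, and approximate the resulting continuous metric by a
smooth one. In this way we may assume that the projections associated with the
splitting have norm at most $2$, that $\|Df|_{E^{cs}}\|<\Gamma$, and that
$\|(Df|_{E^{cu}})^{-1}\|<1/\gamma$. These assumptions, like (\ref{e=bunch}), are
symmetric in $f$ and $f^{-1}$.

For $*=s,u$, let $N_*=\dim E^*$. Let $d^*$ and $m^*$ denote distance and volume
in the leaves of $\W^*$, and let $\W^*_t(y)$ be the closed leafwise ball of
radius $t$ about $y$. By compactness there are $\lambda<1$ and $0<\ell<1$ with
the following properties.

\begin{itemize}
\item[(a)] The functions $\sigma$, $\sigma/\gamma$, $\sigma\Gamma/\gamma$ and
$\Gamma/\tau$ are at most $\lambda$. If $d(x,y)\le\ell$, then
\begin{align*}
\|D_yf|_{E^s}\|&\le\sigma(x), & \|D_yf|_{E^{cs}}\|&\le\lambda\Gamma(x),\\
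\|(D_yf|_{E^u})^{-1}\|&\le1/\tau(x), &
\|(D_yf|_{E^{cu}})^{-1}\|&\le\lambda/\gamma(x).
\end{align*}
\item[(b)] If $d^*(y,z)\le\ell$, then $d^*(y,z)\le2d(y,z)$. For $t\le\ell$, the
volume $m^*(\W^*_t(y))$ is uniformly comparable to $t^{N_*}$.
\item[(c)] On the ball of radius $\ell$ in $T_xM$, the map $\exp_x$ is
$2$-bi-Lipschitz, and $\exp_{fx}^{-1}\circ f\circ\exp_x$ is defined and has
$C^{1+\alpha}$ norm bounded independently of $x$.
\item[(d)] Let $v=v^{cs}+v^u\in T_xM$, with $|v|\le\ell$. Then
$\W^u_{2|v^u|}(\exp_xv)$ contains a point $\exp_x\xi$ with $\xi\in E^{cs}_x$ and
$|\xi-v^{cs}|\le|v^u|/2$. The same holds with $s$ and $u$ exchanged.
\end{itemize}

\noindent Property (d) holds because, in a small exponential chart at $x$, the
local leaves of $\W^*$ are graphs of small slope over $E^*_x$.

The hypothesis on $\mu$ enters only through the following lemma.

\begin{lemma}\label{l=slide}
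There is $0<\delta_0\le\ell/4$ with the following property, where
$\W^*_\loc=\W^*_{4\delta_0}$ and $*$ is $s$ or $u$. If the Borel sets $A$ and
$B$ lie in one ball of radius $\delta_0$, and
$$m^*(A\cap\W^*_\loc(y))\le\theta\,m^*(B\cap\W^*_\loc(y))\qquad\hbox{for every }y\in A,$$
then $\mu(A)\le K^2\theta\,\mu(B)$.
\end{lemma}

\proof Cover $M$ by the interiors of finitely many boxes as in the definition of
uniform smoothness, with plaques of leafwise diameter at most $\ell$. Choose
$\delta_0$ so that every ball of radius $5\delta_0$ lies inside one of them. If
$y$ belongs to the concentric ball $B_0$ of radius $\delta_0$, then the plaque
$P$ of $y$ contains $\W^*_\loc(y)$, and $P\cap B_0=\W^*_\loc(y)\cap B_0$ by (b).
So $m_P(A)\le\theta\,m_P(B)$ for every plaque $P$, and hence
$\mu_P(A)\le K^2\theta\mu_P(B)$. Now integrate over $P$.\eproof

\begin{prop}\label{p=leg}
There are $\delta,C>0$ such that, for all sufficiently small $r$,
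$$\mu(B(x,r))\le C\,\mu(B(x',Cr))$$
for all $x\in M$ and all $x'\in\W^s_\delta(x)\cup\W^u_\delta(x)$.
\end{prop}

By symmetry it is enough to treat $x'\in\W^s_\delta(x)$. The number
$\delta\le\delta_0/100$ will be fixed in Lemma~\ref{l=stable}. In what follows,
$C$ denotes various constants independent of $x$, $x'$, $r$ and $\delta$.
Smallness of $r$ is always uniform in $x$ and $x'$.

For a point $y$ write $y_j=f^jy$. Put $\sigma_j=\sigma(x_0)\cdots\sigma(x_{j-1})$
and define $\gamma_j$ and $\Gamma_j$ in the same way, always along the orbit of
$x$. Let $n$ be the least integer with
\begin{equation}\label{e=n}
\sigma_n\le r\gamma_n ,
\end{equation}
and put $r_j=r\Gamma_j$. Then $n\to\infty$ uniformly as $r\to0$. By minimality
of $n$ we have $r\le C\sigma_n/\gamma_n$, and so (a) gives
\begin{equation}\label{e=small}
r_j\le C\,\frac{\sigma_j\Gamma_j}{\gamma_j}\,\lambda^{n-j}\le C\lambda^n
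\qquad(0\le j\le n).
\end{equation}
Thus all of the radii $r_j$ are small when $r$ is. For $p=x$ or $p=x'$, and
$L\ge1$, define the compact set
$$T(p,L)=\{y: d(y_j,p_j)\le Lr_j\ \hbox{ for }0\le j\le n\}.$$

Let $J^u_n(y)=|\det D_yf^n|_{E^u}|$. The bundle $E^u$ is H\"older continuous, so
$\log J^u_1$ is $\beta$-H\"older for some $\beta>0$. For $y\in T(p,L)$ we have
$d(y_j,x_j)\le\lambda^j+CL\lambda^n$. Hence
$\sum_{j<n}d(y_j,x_j)^\beta\le C$ once $r$ is small in terms of $L$, and then
\begin{equation}\label{e=dist}
C^{-1}\le J^u_n(y)/J^u_n(x)\le C\qquad\hbox{for }y\in T(p,L).
\end{equation}
The next lemma shows that the unstable sections of these sets have volume of
order
$$V=r_n^{N_u}/J^u_n(x).$$
Put $R=1/(1-\lambda)$ and $L_1=R+3$.

\begin{lemma}\label{l=unstable}
For every $L\ge1$ and all sufficiently small $r$:
\begin{itemize}
\item[(1)] if $y\in B(x,r)$, then $m^u(T(x,L_1)\cap\W^u_\loc(y))\ge C^{-1}V$;
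\item[(2)] if $y\in T(x',L)$, then $m^u(T(x',L)\cap\W^u_\loc(y))\le CL^{N_u}V$.
\end{itemize}
\end{lemma}

\proof (1) We construct points $p^j=\exp_{x_j}\xi_j$, for $0\le j\le n$, with
$\xi_j\in E^{cs}_{x_j}$ and
$$|\xi_j|\le3r_j,\qquad p^0\in\W^u_{4r}(y),\qquad p^{j+1}\in\W^u_{r_{j+1}}(fp^j).$$
The point $p^0$ is given by (d). Given $p^j$, property (c) shows that
$fp^j=\exp_{x_{j+1}}v$ with $v=Df\,\xi_j+O(r_j^{1+\alpha})$. In particular
$v^u=O(r_j^{1+\alpha})$. By (d), a move of length $O(r_j^{1+\alpha})$ along
$\W^u$ leads from $fp^j$ to a point $p^{j+1}$ with $\xi_{j+1}\in E^{cs}$ and
$\xi_{j+1}=Df\,\xi_j+O(r_j^{1+\alpha})$. Since $|Df\,\xi_j|\le3\lambda r_{j+1}$,
the required bounds follow from (\ref{e=small}) when $r$ is small.

Let $z\in f^{-n}\W^u_{r_n}(p^n)$. We show by downward induction that
$d^u(z_j,p^j)\le Rr_j$. This holds for $j=n$. If it holds for $j+1$, then
$z_{j+1}$ is joined to $fp^j$ by an unstable arc of length at most
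$(R+1)r_{j+1}$. By (\ref{e=small}) the preimage of this arc lies within $\ell$
of $x_j$, so (a) gives
$$d^u(z_j,p^j)\le(R+1)r_{j+1}/\tau(x_j)\le\lambda(R+1)r_j\le Rr_j.$$
Hence $f^{-n}\W^u_{r_n}(p^n)\subset T(x,L_1)\cap\W^u_\loc(y)$. By (b) and
(\ref{e=dist}), this disk has volume at least $C^{-1}V$.

(2) Let $z\in T(x',L)\cap\W^u_\loc(y)$, so that $d(z_j,y_j)\le2Lr_j$ for
$j\le n$. We claim that $d^u(z_j,y_j)\le4Lr_j$. For $j=0$ this follows from (b).
If it holds for some $j<n$, then $d^u(z_{j+1},y_{j+1})\le\ell$ by
(\ref{e=small}), and (b) gives the claim for $j+1$. So the set in question lies
in $f^{-n}\W^u_{4Lr_n}(y_n)$, and we conclude by (b) and (\ref{e=dist}).\eproof

We turn to the stable direction. The next lemma takes the place of the Lipschitz
property of stable holonomy between center leaves, used in \cite{BW}.

\begin{lemma}\label{l=stable}
There are $\delta$ and $L_2$ such that, for all sufficiently small $r$ and every
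$y\in T(x,L_1)$, some $y'\in\W^s_{8\delta}(y)$ satisfies
$\W^s_r(y')\subset T(x',L_2)$.
\end{lemma}

\proof Take $r$ so small that $L_1r_j\le\delta$ for all $j\le n$. Then
$d(x',y)\le2\delta$, and (d) provides a point $y'\in\W^s_{8\delta}(y)$ with
$\exp_{x'}^{-1}y'\in E^{cu}_{x'}$. By (a) and induction, for $0\le j\le n$,
$$d(x_j,x'_j)\le\delta\sigma_j,\qquad d(y_j,y'_j)\le8\delta\sigma_j,\qquad
d(x_j,y_j)\le L_1r_j .$$
In the chart $\exp_{x'_j}$, write the coordinates of the four points
$x'_j$, $x_j$, $y_j$, $y'_j$ as
$$0,\qquad a_j,\qquad a_j+v_j,\qquad v_j+w_j ,$$
respectively. The vector $w_j$ measures their failure to form a parallelogram.
By (c),
\begin{equation}\label{e=apriori}
|a_j|\le\delta\sigma_j,\qquad|v_j|\le2L_1r_j,\qquad|w_j|\le17\delta\sigma_j .
\end{equation}
We will improve the last bound to $|w_j|\le Cr\gamma_j$.

Let $F=\exp_{x'_{j+1}}^{-1}\circ f\circ\exp_{x'_j}$. Since $F(0)=0$,
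\begin{eqnarray*}
w_{j+1}&=&F(v_j+w_j)-F(a_j+v_j)+F(a_j)\\
&=&\int_0^1DF(v_j+tw_j)\,w_j\,dt+\int_0^1\bigl(DF(tv_j)-DF(a_j+tv_j)\bigr)v_j\,dt .
\end{eqnarray*}
Therefore $w_{j+1}=D_{x'_j}f\,w_j+e_j$, where
\begin{equation}\label{e=error}
|e_j|\le C(|v_j|+|w_j|)^\alpha|w_j|+C|a_j|^\alpha|v_j|
\le C\delta^\alpha|w_j|+Cr\gamma_j .
\end{equation}
The last step uses center bunching, in the form
$\sigma_j^\alpha\Gamma_j\le\gamma_j$.

Put $\omega_j=w_j/\gamma_j$ and $\Omega=\max_{0\le j\le n}|\omega_j|$, and split
$\omega_j=\omega_j^s+\omega_j^{cu}$ at the point $x'_j$. By (a) and
(\ref{e=error}), for $0\le j<n$,
\begin{eqnarray*}
|\omega^s_{j+1}|&\le&\lambda|\omega^s_j|+C(\delta^\alpha\Omega+r),\\
|\omega^{cu}_j|&\le&\lambda|\omega^{cu}_{j+1}|+C(\delta^\alpha\Omega+r).
\end{eqnarray*}
We chose $y'$ so that $v_0+w_0\in E^{cu}$, whence
$|\omega_0^s|=|v_0^s|\le4L_1r$. At the other end, (\ref{e=apriori}) and
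(\ref{e=n}) give $|\omega_n^{cu}|\le34\delta\sigma_n/\gamma_n\le r$. Iterating
the first inequality forward from $0$ and the second backward from $n$, we
obtain
$$\Omega\le C_1(\delta^\alpha\Omega+r),$$
with $C_1$ independent of $\delta$. Fix $\delta$ so that
$C_1\delta^\alpha\le1/2$. Then $\Omega\le2C_1r$. Since $\gamma_j\le\Gamma_j$,
$$d(y'_j,x'_j)=|v_j+w_j|\le(2L_1+2C_1)r_j .$$
Finally, if $z\in\W^s_r(y')$, then $d(z_j,y'_j)\le r\sigma_j\le r_j$. The lemma
holds with $L_2=2L_1+2C_1+1$.\eproof

\noindent{\bf Proof of Proposition \ref{p=leg}:} Put $T=T(x,L_1)$ and
$T'=T(x',L_2)$. For small $r$, all the sets below lie in $B(x,\delta_0)$. We
apply Lemma~\ref{l=slide} three times.

A local unstable leaf through a point of $B(x,r)$ meets this ball in volume at
most $Cr^{N_u}$. By Lemma~\ref{l=unstable}(1), it meets $T$ in volume at least
$C^{-1}V$. So
$$\mu(B(x,r))\le Cr^{N_u}V^{-1}\mu(T).$$
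A local stable leaf through a point of $T$ meets $T$ in volume at most
$Cr^{N_s}$, because $T$ has diameter at most $2L_1r$. By Lemma~\ref{l=stable},
it meets $T'$ in volume at least $C^{-1}r^{N_s}$. So
$$\mu(T)\le C\mu(T').$$
A local unstable leaf through a point $y\in T'$ meets $T'$ in volume at most
$CV$, by Lemma~\ref{l=unstable}(2). The ball $B(x',(L_2+2)r)$ contains
$\W^u_r(y)$. So
$$\mu(T')\le CVr^{-N_u}\mu\bigl(B(x',(L_2+2)r)\bigr).$$
When the three inequalities are combined, the factors $V$ and $r^{N_u}$
cancel.\eproof

We now use accessibility, starting with a standard uniformity argument. Call a
{\em step} a move from a point $y$ to a point of
$\W^s_\delta(y)\cup\W^u_\delta(y)$. The points that can be reached from a fixed
base point in $k$ steps form a compact set, and these sets cover $M$. By Baire's
theorem one of them contains a nonempty open set $O$. The points that can be
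reached from $O$ in $k$ steps of length less than $\delta$ form an open set.
These open sets increase to $M$, so one of them equals $M$. Hence any two points
of $M$ are joined by a bounded number of steps.

Iterating Proposition~\ref{p=leg}, we find a constant $C$ such that
\begin{equation}\label{e=harnack}
\mu(B(x,r))\le C\mu(B(y,Cr))\qquad\hbox{for all }x,y\in M
\end{equation}
and all small $r$. By Fubini's theorem, the integral
$$\int\mu(B(y,t))\,dm(y)=\int m(B(z,t))\,d\mu(z)$$
is comparable to $t^N$ for small $t$. Integrating (\ref{e=harnack}) with respect
to $m$, once in $y$ and once in $x$, therefore gives
$$C^{-1}r^N\le\mu(B(x,r))\le Cr^N$$
for every $x\in M$ and all small $r$. By differentiation of measures, $\mu$ is
absolutely continuous, with density bounded away from $0$ and $\infty$. This
proves Theorem~II.\eproof

\end{document}
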